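# One can hear the shape of a generic closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed surface, a residual set of smooth Riemannian metrics is determined up to isometry by the Laplace spectrum, among all closed Riemannian manifolds. The same holds within every conformal class. No symmetry, analyticity, curvature or closeness assumption is made, and the wave trace on an arbitrarily short time interval suffices.

## 1. Introduction

All metrics are smooth. Let $E_j$ be the eigenvalues of the Laplacian $\Delta_g\ge0$, and let $w_g(t)=\sum_j\cos(t\sqrt{E_j})$ be the wave trace.

Henheik, Kaloshin, Li and Vig [HKLV] prove that a generic Liouville metric on $\mathbb T^2$ has no nontrivial isospectral conformal deformation that is affine in the parameter. They conjecture that Liouville metrics are locally determined by their spectra. Behind this lies a basic question of inverse spectral theory (see the introduction of [Z2]): *does the spectrum determine a generic metric?* It does not determine every metric [V, Su].

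The main previous results for closed surfaces are the following.

- Wolpert proved generic determination for the finite-dimensional family of hyperbolic surfaces [W]; see also [BLS].
- Zelditch proved determination within a class of analytic surfaces of revolution [Z1].
- Isospectral deformations are trivial in negative curvature [GK] and for Anosov surfaces [PSU]. Special deformations of Liouville tori are treated in [HKLV].
- For arbitrary metrics, isospectral sets are compact [OPS].

To my knowledge, it was not known on any closed surface that a generic metric is spectrally determined, or even that it has no nontrivial isospectral deformation.

**Theorem 1.** *Let $M$ be a closed connected surface, orientable or not. Let $\mathcal M$ be the space of all metrics on $M$, or any one conformal class, with the $C^\infty$ topology. There is a residual set $\mathcal R\subset\mathcal M$ with the following property. If $g\in\mathcal R$ and $(\Sigma,h)$ is a closed connected Riemannian manifold with $w_h=w_g$ on some neighbourhood of $t=0$, then $(\Sigma,h)$ is isometric to $(M,g)$.*

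*In particular, every closed Riemannian manifold isospectral to $(M,g)$ is isometric to it.*

Only $g$ is generic; $h$ is arbitrary. Liouville metrics form a meagre set, so the theorem does not decide the conjecture of [HKLV]. The following elementary example shows that genericity is needed even in their setting.

**Proposition 2.** *Every $C^\infty$ neighbourhood of the flat metric on $\mathbb R^2/\mathbb Z^2$ contains two isospectral, non-isometric Liouville metrics.*

**Idea of the proof.** Suppose that every metric in an open set has a non-isometric isospectral rival. Add to such a metric finitely many tiny wave packets with distinct wavelengths. They act as weak mirrors.

1. Second-order terms of spectral traces force the rival to carry a perturbation with the same mass at each of these wavelengths.
2. A wave reflected around a triangle of mirrors gives a third-order signal that is, up to an absolute constant, as large as possible. The rival must therefore spend a fixed fraction of the mass of each mirror on triangles with the same angles and perimeter.
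3. If many triangles share one mirror, many of their copies share a vertex. Gauss–Bonnet then identifies the curvature jets at the two vertices. These jets determine a generic metric.

Some ingredients have antecedents. The positivity in §4 is an analogue of the positivity of leading terms of heat invariants used in [OPS]. The vanishing in §4 is a curved version of the constancy of the two-dimensional Lindhard function below twice the Fermi momentum [St]. Nonlinear interactions of waves are used for a different inverse problem in [KLU]. Lemma 10 is a variant of Sunada's observation that generic metrics have no local isometries [Su].

## 2. Conventions and a Baire reduction

The symbol $\|\cdot\|$ denotes the $L^2$ norm or operator norm. We use the standard semiclassical calculus, including the functional calculus, the sharp Gårding inequality and defect measures [Zw, DS]. Its estimates with remainder $O(\hbar)$ involve a bounded number of derivatives of the symbols. Fix an integer $k_0\ge10$ much larger than that number.

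A *bounded class* on a closed connected surface $\Sigma$ is a set
$$\mathcal K=\{\rho b_0:\ b_0\in\mathcal C,\ \rho\in C^\infty(\Sigma),\ \rho\ge 1/A,\ \|\rho\|_{H^{k_0}}\le A\},$$
where $\mathcal C$ is a $C^\infty$-compact set of metrics. By uniformization and the finite dimensionality of moduli spaces, countably many bounded classes contain all closed connected Riemannian surfaces up to isometry. Uniformly on a bounded class, for $0<\hbar\le1$, we have Agmon's inequality
$$\|u\|_\infty\le C\hbar^{-1}\|u\|^{1/2}\|(1+\hbar^2\Delta)u\|^{1/2}.\tag{2.1}$$

Fix $\tau>0$, and write $g\sim h$ if $w_g=w_h$ on $(-\tau,\tau)$. Then, for $F\in C_c^\infty(\mathbb R)$,
$$\operatorname{tr}F(\hbar^2\Delta_g)-\operatorname{tr}F(\hbar^2\Delta_h)=O(\hbar^\infty),\tag{2.2}$$
uniformly when $g,h$ lie in bounded classes. Indeed, $F(\hbar^2y^2)=\int\hbar^{-1}\phi(t/\hbar)\cos(ty)\,dt$ with $\phi$ Schwartz. A smooth cutoff to $|t|<\tau$ changes this by $O(\hbar^\infty\langle y\rangle^{-\infty})$. By Weyl's law and (4.4) below, $g\sim h$ implies equality of dimensions, areas and Euler characteristics.

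Fix also a bounded class $\mathcal K$. A *rival* of $g\in\mathcal M$ is a metric $h\in\mathcal K$ with $h\sim g$ and Gromov–Hausdorff distance $d_{GH}(g,h)\ge\tau$. This relation passes to $C^0$ limits of pairs, provided the limits are smooth. This follows from the min–max principle and weak compactness in $H^{k_0}$.

Let $\mathcal B=\mathcal B(\mathcal K,\tau)$ be the set of $g\in\mathcal M$ that have a rival. We prove that **$\mathcal B$ is closed and has empty interior.** Theorem 1 follows by removing these sets for countably many $\mathcal K$ and for $\tau=1,\frac12,\frac13,\dots$

## 3. The perturbation series

Let $b$ lie in a bounded class. Put $P=\hbar^2\Delta_b$ and $G_z=(P-z)^{-1}$. For a smooth real function $W$ with $|W|\le\frac12$,
$$P_W:=\hbar^2\Delta_{(1+W)b}=(1+W)^{-1}P.$$
Write $d_z=\operatorname{dist}(z,[0,\infty))$.

**Lemma 3.** *Let $F(E)=\int(E-z)^{-1}d\gamma(z)$ be a Schwartz function on $[0,\infty)$, where $\gamma$ is a complex measure with $[\gamma]:=\int(\langle z\rangle^2/d_z)^5\,d|\gamma|<\infty$. For $m=3,4$,*
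$$\operatorname{tr}F(P_W)=\sum_{k<m}T_k+O\big([\gamma]\,\hbar^{-2}\|W\|^2\|W\|_\infty^{m-2}\big).$$
*Here $T_0=\operatorname{tr}F(P)$, $T_1=-\operatorname{tr}(WPF'(P))$, and*
$$T_k=\frac1k\int\partial_z\big(z^k\operatorname{tr}(G_zW)^k\big)\,d\gamma(z)\qquad(k\ge2).$$

*Proof.* Let $H=(P-z-zW)^{-1}$. Then $(P_W-z)^{-1}=z^{-1}(HP-1)$ and $H=G_z+zHWG_z$. Iterating,
$$(P_W-z)^{-1}=G_z+\sum_{k=1}^{m-1}z^{k-1}(G_zW)^kPG_z+z^{m-1}HW(G_zW)^{m-1}PG_z.$$
We have $\|H\|+\|G_z\|\le C/d_z$ and $\|(1+P)G_z\|\le C\langle z\rangle/d_z$. By (2.1), the Hilbert–Schmidt norm of $G_zW$ is at most $C\hbar^{-1}\|W\|\langle z\rangle/d_z$. Using this for two factors bounds the trace norm of the last term as claimed.

For $k\ge2$, the formula for $T_k$ follows from $PG_z=1+zG_z$ and $\partial_zG_z=G_z^2$. The integral of the term $k=1$ is trace class because all the other integrals are. Computing its trace in an eigenbasis of $P$ gives $T_1$. ∎

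## 4. The smoothed counting function

Call a real $F\in C_c^\infty(\mathbb R)$ *admissible* if it is constant near $0$. Define
$$\Phi_F(h,\hbar)=\hbar^2\operatorname{tr}F(\hbar^2\Delta_h)-\frac{\operatorname{Area}(h)}{4\pi}\int_0^\infty F-\hbar^2\frac{\chi(\Sigma)}6F(0).$$
By (2.2), $g\sim h$ implies $\Phi_F(g,\hbar)=\Phi_F(h,\hbar)+O(\hbar^\infty)$.

Put $f(E)=-E^2F'(E)/8\pi$ for $E\ge0$. Every real $f\in C_c^\infty(0,\infty)$ arises in this way. Set
$$q_F(X)=\int_0^1f\big(s(1-s)X\big)\,ds=\frac2X\int_0^{X/4}\frac{f(E)\,dE}{\sqrt{1-4E/X}}.$$
This is a symbol of order $-1$ that vanishes near $0$. It is nonnegative when $F$ is nonincreasing on $[0,\infty)$. Finally, let
$$\mathcal N_W(X)=\big\langle(1+P)^{-1}\mathbf 1_{P\ge X}W,W\big\rangle .$$

**Lemma 4.** *Fix $0<\sigma\le1$ and an admissible $F$. Let $b=\rho b_0$ range over a bounded class, subject to $\|\rho\|_{C^{j+1}}\le A_j\hbar^{-(1-\sigma)j}$ for all $j\ge0$. There is an operator $Q$ such that, uniformly for $|W|\le\frac12$,*
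$$\Phi_F((1+W)b,\hbar)=\langle QW,W\rangle+O(\|W\|_\infty\|W\|^2)+O(\hbar^\infty),\tag{4.1}$$
$$\big\|Q-\operatorname{Op}\big(q_F(|\xi|_b^2)\big)\big\|=O(\hbar).\tag{4.2}$$
*If $\sigma=1$ and $F$ is constant on a neighbourhood of $[0,X/4]$, then*
$$\big|\langle (Q-q_F(P))W,W\rangle\big|\le C\hbar\,\mathcal N_W(X)+O(\hbar^\infty)\|W\|^2.\tag{4.3}$$

*Proof.* Use Lemma 3 with the Helffer–Sjöstrand measure $d\gamma=\pi^{-1}\bar\partial\tilde F\,d^2z$, where $\tilde F$ is a compactly supported almost analytic extension. It satisfies $\int z^n(E-z)^{-1}d\gamma=E^nF(E)$. It absorbs all powers of $|\operatorname{Im}z|^{-1}$, which we therefore omit from the estimates.

*The parametrix.* In a chart, the usual recursion for the left symbol of $G_z$ gives $r_0=(|\eta|_x^2-z)^{-1}$. It gives $r_j$ as a finite sum of terms
$$c(x)\,\eta^\alpha(|\eta|_x^2-z)^{-n},\qquad 2n=|\alpha|+j+2.$$
Here $c$ is a monomial in the entries of $b^{-1}$ and derivatives of $b$, with $j$ derivatives in total. For $j\ge1$, the function $\hbar^jc$ and all its $\hbar\partial_x$-derivatives are thus $O(\hbar^{1+\sigma(j-1)})$.

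Let $B=\operatorname{Op}(\sum_{j<J}\hbar^jr_j)$ with $J\ge3$. Take cutoffs in the chart with $\tilde\chi=1$ near $\operatorname{supp}\chi$. Then $(P-z)\tilde\chi B\chi=\chi+\mathcal E$, and the kernel of $\mathcal E$ is $O(\hbar^{\sigma J-2})$. By (2.1), the kernel of $G_z\chi-\tilde\chi B\chi=-G_z\mathcal E$ is uniformly $O(\hbar^{\sigma J-3})$. Since $J$ is arbitrary, we may compute with $B$.

*The terms $T_0$ and $T_1$.* A term of $r_j$ contributes a multiple of $\int\eta^\alpha F^{(n-1)}(|\eta|_x^2)\,d\eta$ to $F(P)(x,x)$. This vanishes for odd $j$. For even $j\ge2$ it is a multiple of $F^{(j/2-1)}(0)$, which vanishes for $j\ge4$. The two remaining universal coefficients are those of the heat expansion, so
$$F(P)(x,x)=\frac1{4\pi\hbar^2}\int_0^\infty F+\frac{K_b(x)}{12\pi}F(0)+O(\hbar^\infty).\tag{4.4}$$
Apply this to $F$ and to $EF'(E)$. Up to $O(\hbar^\infty)$, the quantity $\hbar^2(T_0+T_1)$ equals the terms subtracted in $\Phi_F((1+W)b,\hbar)$. Thus (4.1) holds with the symmetric kernel
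$$Q(x,y)=\frac{\hbar^2}2\int\partial_z\big(z^2G_z(x,y)^2\big)\,d\gamma(z).$$

*The symbol of $Q$.* Multiplying kernels convolves left symbols. So locally, up to errors of arbitrarily high order in $\hbar$,
$$Q=\operatorname{Op}\Big(\sum\hbar^{j+j'}q_{jj'}\Big)(\det b)^{-1/2},\qquad
q_{jj'}=\frac1{8\pi^2}\int\partial_z\Big(z^2\int r_j(x,\eta)\,r_{j'}(x,\xi-\eta)\,d\eta\Big)d\gamma.$$
Combine the two denominators using Feynman's identity
$$Y^{-n}Z^{-n'}=\frac{(n+n'-1)!}{(n-1)!\,(n'-1)!}\int_0^1\frac{(1-s)^{n-1}s^{n'-1}\,ds}{((1-s)Y+sZ)^{n+n'}}.$$
The combined denominator is $|\eta-s\xi|_x^2+E_s-z$, where $E_s=s(1-s)|\xi|_x^2$. The numerator has degree at most $2(n+n')-4$ in $\eta$.

Because the dimension is two, the $\eta$-integral is a combination of powers $(E_s-z)^{-l}$ with **integers** $l\ge1$. Its coefficients are polynomials in $(s,\xi)$. Moreover,
$$\int\partial_z\big(z^2(E-z)^{-l}\big)\,d\gamma=8\pi\frac{(-1)^{l-1}}{(l-1)!}f^{(l-1)}(E).$$
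This has two consequences. First, $q_{00}=(\det b)^{1/2}q_F(|\xi|_x^2)$. Second, since $E_s\le|\xi|_x^2/4$, *every* $q_{jj'}$ vanishes at $(x,\xi)$ if $F$ is constant near $[0,|\xi|_x^2/4]$.

For $j+j'\ge1$ we have $\int\langle\eta\rangle^{-2-j}\langle\xi-\eta\rangle^{-2-j'}d\eta\le C\langle\xi\rangle^{-2}$. Hence $\hbar^{j+j'}q_{jj'}$ and all its $(\hbar\partial_x,\partial_\xi)$-derivatives are $O(\hbar\langle\xi\rangle^{-2})$. The Calderón–Vaillancourt theorem, in the variable $x/\hbar$, gives (4.2).

Now let $\sigma=1$. The same bounds and the functional calculus give
$$|\langle(Q-q_F(P))u,u\rangle|\le C\hbar\langle(1+P)^{-1}u,u\rangle+O(\hbar^\infty)\|u\|^2 .$$
If $F$ is constant near $[0,X/4]$, the vanishing of the symbols gives $\psi(P)Q=O(\hbar^\infty)$ for some $\psi\in C_c^\infty$ equal to $1$ on $[0,X]$. By symmetry $Q\psi(P)=O(\hbar^\infty)$ too. Also $q_F=0$ on $[0,X]$. Taking $u=\mathbf 1_{P\ge X}W$ proves (4.3). ∎

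## 5. Rivals have uniformly smooth backgrounds

**Proposition 5.** *For each compact $\mathcal G\subset\mathcal M$ there are a $C^\infty$-compact set $\mathcal H$ of metrics on $\Sigma$ and a constant $C$ with the following property. Let $g\in\mathcal G$, $\lambda\ge1$, $\varepsilon>0$, and suppose*
$$|W|\le\tfrac12,\qquad\|W\|_{H^{k_0}}\le1,\qquad\|(1+\lambda^{-2}\Delta_g)^{3/2}W\|\le\varepsilon .$$
*If $h\in\mathcal K$ and $h\sim(1+W)g$, then $h=(1+V)b$ with $b\in\mathcal H$ and $\|(1+\lambda^{-2}\Delta_b)V\|\le C\varepsilon$.*

*Proof.* For any metric $\rho b_0$ in a bounded class, let $\Pi_\mu$ be the spectral projection of $\sqrt{\Delta_{b_0}}$ onto $[0,\mu]$. Put $e(\mu)=\|\rho-\Pi_\mu\rho\|$. Fix a nonzero admissible $F$ that is nonincreasing on $[0,\infty)$. Given $L\ge3$, put $\sigma=1/(4L)$.

*Step 1: $\Phi_F$ measures $e$.* For large $\mu$, apply Lemma 4 with $\hbar=1/\mu$ and background $\rho_<b_0$, where $\rho_<=\Pi_{\mu^{1-\sigma}}\rho$. Its hypotheses follow from Sobolev embedding. The perturbation $(\rho-\rho_<)/\rho_<$ is $O(\mu^{-1})$ in $L^\infty$.

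The symbol $\rho_<^{-1}q_F(\rho_<^{-1}|\xi|_{b_0}^2)$ lies between two symbols $q_\pm(|\xi|^2_{b_0})\ge0$ that depend only on the class. We can take $q_\pm$ of order $-1$ and vanishing near $0$, with $q_->0$ on some interval $[X_0,4X_0]$. By (4.1), (4.2) and the sharp Gårding inequality,
$$\langle q_-(\mu^{-2}\Delta_{b_0})\rho,\rho\rangle-\mathrm{err}\le\Phi_F(\rho b_0,\mu^{-1})\le\langle q_+(\mu^{-2}\Delta_{b_0})\rho,\rho\rangle+\mathrm{err},$$
where $\mathrm{err}=C_L\big(\mu^{-1}e(\mu^{1-\sigma})^2+\mu^{-2L}\big)$. Summing over the scales $2^j\mu$ gives
$$C^{-1}e(C\mu)^2-2\,\mathrm{err}\le\sum_{j\ge0}\Phi_F(\rho b_0,2^{-j}\mu^{-1})\le Ce(\mu/C)^2+2\,\mathrm{err},$$
with $C$ independent of $L$.

*Step 2: bootstrap.* For the metric $(1+W)g$, the function $e$ is at most $\omega(\mu):=\varepsilon(1+\mu^2/\lambda^2)^{-3/2}$. From now on, $e$ refers to $h=\rho b_0$. Step 1 and (2.2) give, for large $\mu$,
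$$e(C_0\mu)^2\le C_0\,\omega(\mu/C_0)^2+C_L\mu^{-1}\big(\omega(\mu^{1-\sigma})^2+e(\mu^{1-\sigma})^2\big)+C_L\mu^{-2L},$$
with $C_0\ge1$ independent of $L$.

Put $\Omega=\omega+D\mu^{-L}$ and $Y=\sup_{\mu\ge1}e/\Omega$. This supremum is finite because $h$ is smooth. Both $\mu^3\omega$ and $\mu^L\Omega$ are nondecreasing. After division by $\Omega(C_0\mu)^2$, the three terms on the right are therefore at most
$$C_0^{13},\qquad C_LC_0^{2L}\mu^{-1/2}(1+Y^2),\qquad C_LC_0^{2L}D^{-2}.$$
The second is at most $\frac12(1+Y^2)$ for $\mu\ge\mu_1(L)$. Choose $D=D(L)$ so that the third is at most $1$ and $e\le\Omega$ on $[1,C_0\mu_1]$. Then $Y^2\le2C_0^{13}+3$. Consequently
$$e(\mu)\le C_1\omega(\mu)+D_L\mu^{-L}\qquad(\mu\ge1,\ L\ge3),$$
where $C_1$ is independent of $L$, and no constant depends on $\varepsilon$ or $\lambda$.

*Step 3: the splitting.* Fix $\mu_0$ so that $\Pi_\mu\rho\ge1/(2A)$ for $\mu\ge\mu_0$. Let $\mu_*$ be the first term of the sequence $2^j\mu_0$, $j\ge0$, from which on $e\le2C_1\omega$ holds along that sequence. It exists because $h$ is smooth.

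If $\mu_*>\mu_0$, then $C_1\omega(\mu)\le D_L\mu^{-L}$ at $\mu=\mu_*/2$, and hence for all smaller $\mu$. So $e\le2D_L\mu^{-L}$ on $[1,\mu_*/2]$, for every $L$. Whether or not $\mu_*>\mu_0$, the function $\rho_*=\Pi_{\mu_*}\rho$ therefore lies in a fixed bounded subset of $C^\infty$.

Summing $e\le2C_1\omega$ dyadically over $\mu\ge\mu_*$ gives $\|(1+\lambda^{-2}\Delta_{b_0})(\rho-\rho_*)\|\le C\varepsilon$. Take $b=\rho_*b_0$ and $V=(\rho-\rho_*)/\rho_*$. ∎

Taking $W=0$ and letting $\varepsilon\to0$ shows that all rivals of metrics in $\mathcal G$ lie in $\mathcal H$. Applied to a convergent sequence and its limit, this proves that **$\mathcal B$ is closed**.

## 6. The wave trace at a small positive time

In this section $b$ ranges over a $C^\infty$-compact set $\mathcal H$, and $r>0$ is sufficiently small in terms of $\mathcal H$. Fix $t_0\in[r,2r]$ and $\kappa\in[0.99,1.01]$. We let $\lambda\to\infty$, with $\hbar=1/\lambda$ and $P=\lambda^{-2}\Delta_b$. Constants may depend on $r$ unless they are called absolute.

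Fix $\beta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and set
$$\vartheta(t)=e^{i\kappa\lambda t}\beta\big(\lambda^{1/2}(t-t_0)\big),\qquad\mathcal Z(h)=\langle w_h,\vartheta(t)/t\rangle .$$
The transform $\hat\vartheta(\nu)=\int e^{-i\nu t}\vartheta(t)\,dt$ has $L^1$ norm $\|\hat\beta\|_1$.

### The outgoing kernel

We use Hadamard's construction ([F, Ch. 6], [H2, §§17.4–17.5]). For positive $t$ below the injectivity radius, $\sin(t\sqrt\Delta)/\sqrt\Delta$ has kernel
$$(2\pi)^{-1}U(t,x,y)(t^2-d^2)_+^{-1/2},\qquad d=d(x,y).$$
Here $U$ is smooth up to $t=0$, uniformly over $\mathcal H$, and $U(0,x,x)=1$.

Let $\zeta$ be a fixed cutoff supported below the injectivity radius and equal to $1$ near $0$. We may assume $\zeta=1$ on $[0,3r]$. The operator $G^\flat_\nu=\int_0^\infty\zeta(t)e^{i\nu t}\frac{\sin t\sqrt\Delta}{\sqrt\Delta}\,dt$ has kernel $e^{i\nu d}a(x,y,\nu)$, where
$$a=\frac1{2\pi}\int_0^\infty e^{i\nu s}\,\frac{(\zeta U)(s+d,x,y)}{\sqrt{s(s+2d)}}\,ds.$$
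Integration by parts gives $|(\nu\partial_\nu)^la|\le C_l(1+|\log d|)$ for real $\nu$. Away from the diagonal, $a$ is a symbol of order $-\frac12$ in $\nu$, smooth in $(x,y)$. For $0<d\le3r$,
$$a=\nu^{-1/2}a_0+O(\nu^{-3/2}),\qquad a_0=e^{i\pi/4}(8\pi d)^{-1/2}U(d,x,y).\tag{6.1}$$

We use two standard nonstationary phase facts.

- **(N1)** In $\int\hat\vartheta(\nu)e^{i\nu\ell}\nu^{2k}\prod a\,d\nu$, the range $|\nu-\kappa\lambda|>\lambda^{2/3}$ contributes $O(\lambda^{-\infty})$. The whole integral is $O(\lambda^{-\infty})$ where $|\ell-t_0|$ is bounded below. Both bounds hold up to the harmless factors $1+|\log d|$.
- **(N2)** Let $|\nu-\kappa\lambda|\le\lambda^{2/3}$, and let $\varphi$ and $A$ be smooth with uniform bounds. Suppose the semiclassical pseudodifferential operator $B$ is microlocally zero near $\{(x,-\kappa\,d\varphi(x)):x\in\operatorname{supp}A\}$. Then $\int e^{i\nu\varphi}A\,Bu=O(\lambda^{-\infty})\|u\|$.

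### The triangle form

For a small geodesic triangle $x=(x_0,x_1,x_2)$, let $\ell(x)$ be its perimeter and $\theta_j$ its angles. Its *corners* are the covectors
$$(x_j,\xi_j),\qquad\xi_j=-\kappa\,d_{x_j}\ell .$$
The covector $\xi_j$ points along the inner bisector and has length $2\kappa\cos(\theta_j/2)$.

Let $\chi_0\in C_c^\infty(\frac12,3)$ equal $1$ near $[1,2]$. Let $\chi_1$ be smooth, equal to $0$ below $\pi/8$ and to $1$ above $\pi/7$. Put $\Xi=\chi_0(\ell/r)\prod_j\chi_1(\theta_j)$, extended by zero to degenerate triples. This is a smooth function supported on uniformly nondegenerate triangles. With indices modulo $3$, define the symmetric trilinear form
$$S_\lambda(u_0,u_1,u_2)=\frac{\lambda^{-3}}{12\pi}\int_{|\nu-\kappa\lambda|\le\lambda^{2/3}}\hat\vartheta(\nu)\,\nu^6\int_{\Sigma^3}e^{i\nu\ell}\,\Xi\prod_j a(x_j,x_{j+1},\nu)\,u_j(x_j)\,dx\,d\nu .$$

**Lemma 6.** *(a) There is an absolute constant $C_*$ such that $|S_\lambda(u_0,u_1,u_2)|\le C_*\prod_j\|u_j\|$ for large $\lambda$.*

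*(b) Suppose $b=b_\lambda\to h$ in $\mathcal H$. Let $u_j=u_{j,\lambda}$ have $(1+P)u_j$ bounded in $L^2$, and compactly supported defect measures $\mathsf m_j$. Suppose no $h$-triangle with perimeter $t_0$ and all angles at least $\pi/8$ has its $j$-th corner in $\operatorname{supp}\mathsf m_j$ for every $j$. Then $S_\lambda(u_0,u_1,u_2)\to0$.*

*Proof.* (a) First consider a metric close to the Euclidean one, in sufficiently many derivatives, on a ball of fixed size. Let $A$ be supported where each $y_j$ lies in a small disc about the $j$-th vertex of a fixed nondegenerate triangle. We claim that, for an absolute $k$ and large $\nu$,
$$\Big|\int e^{i\nu\ell(y)}A(y)\prod_j u_j(y_j)\,dy\Big|\le C\nu^{-3/2}\|A\|_{C^k}\prod_j\|u_j\|.\tag{6.2}$$

Let $\Gamma_j(s)$ be a short segment crossing the side from vertex $j$ to vertex $j+1$ orthogonally at its midpoint. The function $d(y_j,\Gamma_j(s))+d(\Gamma_j(s),y_{j+1})$ has a unique critical point in $s$. It is nondegenerate, with critical value $d(y_j,y_{j+1})$. If $\chi(s)$ is a cutoff equal to $1$ near all these critical points, stationary phase gives
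$$\int e^{i\nu(d(y_j,\Gamma_j(s))+d(\Gamma_j(s),y_{j+1}))}\chi(s)\,ds=\nu^{-1/2}e^{i\nu d(y_j,y_{j+1})}c_j,$$
where $c_j$ and $1/c_j$ are bounded in $C^k$.

Substitute this for the three sides. Expand $A/(c_0c_1c_2)$ in an absolutely convergent Fourier series, and absorb the exponentials into the $u_j$. We are left with
$$\nu^{3/2}\int H_0(s_2,s_0)H_1(s_0,s_1)H_2(s_1,s_2)\prod_j\chi(s_j)\,ds,$$
$$H_j(s,s')=\int e^{i\nu(d(\Gamma_{j-1}(s),y)+d(y,\Gamma_j(s')))}u_j(y)\,dy .$$
The rows of the mixed Hessian of this phase are nonzero normals to the two geodesics meeting at $y$, so they are independent. Hörmander's theorem [H1] says that an oscillatory integral operator on $\mathbb R^2$ with nondegenerate mixed Hessian has norm $O(\nu^{-1})$. Hence $\|H_j\|\le C\nu^{-1}\|u_j\|$. By Cauchy–Schwarz, the $s$-integral is at most $\prod_j\|H_j\|$. This proves (6.2).

Now cover $\Sigma$ by balls of radius $r$ whose fivefold enlargements have absolutely bounded overlap. In each, use rescaled normal coordinates $x=ry$, a finite partition of unity, and (6.2) with frequency $\nu r$. By (6.1), the inner integral in $S_\lambda$ is locally bounded by an absolute constant times
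$$(\nu r)^{-3/2}\cdot r^6\cdot(\nu r)^{-3/2}\cdot r^{-3}\prod_j\|u_j\|_{\rm loc}=\nu^{-3}\prod_j\|u_j\|_{\rm loc}.$$
The four factors come from the amplitude, the Jacobian, (6.2), and the rescaling of the norms. Sum over the balls by Cauchy–Schwarz and integrate in $\nu$.

(b) By compactness, we can choose $\psi_j\in C_c^\infty(T^*\Sigma)$ equal to $1$ near $\operatorname{supp}\mathsf m_j$, and $c>0$, with the following property. For large $\lambda$, at each point of $\operatorname{supp}\Xi$, either $|\ell-t_0|>c$ or some $j$-th corner is at distance more than $c$ from $\operatorname{supp}\psi_j$. By (a), replacing $u_j$ by $\operatorname{Op}(\psi_j)u_j$ costs $o(1)$. Conclude by a partition of unity, (N1) and (N2). ∎

**Lemma 7.** *Let $\varepsilon=\lambda^{-N}$ with $N\ge30$. If $\|(1+P)V\|=O(\varepsilon)$ and $\mathcal N_V(3.4)=o(\lambda\varepsilon^3)$, then*
$$\mathcal Z((1+V)b)=\lambda^3S_\lambda(V,V,V)+o(\lambda^3\varepsilon^3).$$

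*Proof.* Put $\varphi=\vartheta/t$. Apply Lemma 3 to the unscaled operator $\Delta_b$ and the function
$$F(E)=\int\varphi(t)\cos(t\sqrt E)\,dt=\frac1{2\pi i}\int_{\mathbb R+i}\frac{\nu\hat\varphi(\nu)}{E-\nu^2}\,d\nu .$$
Here $[\gamma]=O(\lambda^{21})$, and $\|V\|_\infty=O(\lambda\varepsilon)$ by (2.1). The remainder for $m=4$ is thus $O(\lambda^{23}\varepsilon^4)=o(\lambda^3\varepsilon^3)$. The terms $T_0,T_1$ are $O(\lambda^{-\infty})$, since the wave kernel on the diagonal is smooth near $t_0$. For $k=2,3$, integration by parts gives
$$T_k=\frac1{4\pi k}\int_{\mathbb R+i}\hat\vartheta(\nu)\nu^{2k}\operatorname{tr}\big((\Delta_b-\nu^2)^{-1}V\big)^k\,d\nu .$$

Write each resolvent as $\int_0^\infty e^{i\nu t_j}\frac{\sin t_j\sqrt\Delta}{\sqrt\Delta}\,dt_j$. Before taking the trace, the $\nu$-integral restricts the sum of the $k$ times to $\operatorname{supp}\vartheta$. We may therefore replace each resolvent by $G_\nu^\flat$, and then move the contour to $\mathbb R$.

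*The quadratic term.* By (N1), $T_2$ is, up to $O(\lambda^{-\infty})$, the quadratic form with kernel $\int\vartheta(t)J_t\,dt$, where
$$J_t=\frac1{8\pi}\int e^{i\nu(2d-t)}\psi(\nu/\lambda)\chi_0(2d/r)\,\nu^4a^2\,d\nu .$$
Here $\psi\in C_c^\infty(0,\infty)$ equals $1$ near $\kappa$. The amplitude is $\lambda^{5/2}$ times a bounded symbol of order $\frac12$. So $\lambda^{-5/2}J_t$ is a bounded family of Fourier integral operators of order zero, associated with graphs of the geodesic flow. Such a family is bounded on $L^2$ [H2, Theorem 25.3.1]. Since $\|\vartheta\|_1=O(\lambda^{-1/2})$, the form $T_2$ has norm $O(\lambda^2)$.

By (N1) and (N2), only covectors with $|\xi|^2=4\kappa^2\in(3.9,4.1)$ contribute. Hence
$$|T_2|\le C\lambda^2\mathcal N_V(3.4)+O(\lambda^{-\infty})=o(\lambda^3\varepsilon^3).$$

*The cubic term.* Let $V'=\psi_1(P)V$, where $0\le\psi_1\le1$ is a cutoff equal to $1$ on $[0,3.4]$ and supported below $3.5$. Hölder's inequality gives
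$$\|V-V'\|\le\mathcal N_V(3.4)^{1/3}\|(1+P)V\|^{1/3}=O(\lambda^{1/3}\varepsilon^{4/3}).$$
The kernel of $T_3$ is $O(\lambda^6)$ in $L^2(\Sigma^3)$. Replacing $V$ by $V'$ in $T_3$, or in $\lambda^3S_\lambda$, therefore costs $o(\lambda^3\varepsilon^3)$.

By (N1), we may insert $\chi_0(\ell/r)$ in the kernel of $T_3$. The support of $\chi_0(\ell/r)-\Xi$ is covered by the three open sets on which $x_j$ differs from the other two points and $\theta_j<\pi/6$. On the $j$-th set, the phase and amplitude are smooth in $x_j$, and
$$|\xi_j|^2=\kappa^2(2+2\cos\theta_j)>3.6 .$$
Integrating first in $x_j$, (N2) shows that these pieces are negligible. What remains is $\lambda^3S_\lambda(V',V',V')$. ∎

## 7. Rivals copy triangles

### A family of Euclidean triangles

For $R=(R_0,R_1,R_2)$ near $(\sqrt3,\sqrt3,\sqrt3)$, the equations
$$R_j=2\kappa\cos(\theta_j/2),\qquad\theta_0+\theta_1+\theta_2=\pi$$
define analytic functions $\kappa(R)$ and $\theta_j(R)$. We restrict to a small cube on which $R_j<1.75$, $|\kappa-1|<0.01$ and $\theta_j>\pi/4$.

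For $t\in(1,2)$, let $D(R,t)\subset\mathbb R^2$ be the counterclockwise triangle $(0,z_1,z_2)$ with these angles and perimeter $t$, whose angle at $0$ is bisected by the positive horizontal axis.

Given integers $m$ and $n\ge55$, choose numbers $R_0^i$ and $R_1^{ik},R_2^{ik},t^{ik}$ for $i\le m$ and $k\le n$. Write $D^{ik}$ and $\kappa^{ik}$ for the triangle and the value of $\kappa$ attached to $(R_0^i,R_1^{ik},R_2^{ik},t^{ik})$. We require:

- **(G1)** The $m(2n+1)$ chosen numbers $R$ are distinct, and $\kappa$ takes different values on different three-element multisets of them.
- **(G2)** For each $i$, no nonzero polynomial of degree at most $9$ has zero integral over $55$ of the triangles $D^{ik}$.

Both conditions hold for generic choices. For (G1), $\kappa$ is symmetric and homogeneous of degree one. Its differential at the centre of the cube is thus a nonzero multiple of $dR_0+dR_1+dR_2$. Different multisets therefore give different analytic functions of the parameters.

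For (G2), fix $R_0$. The triangles $D(R,t)$ fill an open subset of all triangles with the given vertex and bisector. If $p(sz_1+s'z_2)=\sum c_{jl}s^js'^l$, then the integral of $p$ over the triangle $(0,\alpha z_1,\alpha'z_2)$ is
$$|\det(z_1,z_2)|\sum c_{jl}\frac{j!\,l!}{(j+l+2)!}\alpha^{j+1}\alpha'^{\,l+1}.$$
So these integrals span the dual of the $55$-dimensional space of polynomials. Each relevant determinant is then a nonzero analytic function.

Now fix $p_1,\dots,p_m\in M$ and $g$-normal coordinates at each. Let $D_r^{ik}$ be the geodesic triangle with vertices $(0,rz_1,rz_2)$ in the coordinates at $p_i$, where $D^{ik}=(0,z_1,z_2)$.

A *copy* of $D_r^{ik}$ in a normal coordinate system on $(\Sigma,h)$ is a geodesic triangle $(0,\alpha rz_1,\alpha'rz_2)$, with $\alpha,\alpha'>0$, that has the same perimeter and the same ordered angles.

**Proposition 8.** *There is an absolute constant $c_*>0$ with the following property. Let $g$ be an interior point of $\mathcal B$, and let $\mathcal H$ be given by Proposition 5 for $\mathcal G=\{g\}$. Fix data as above. For every sufficiently small $r$ there is a rival $h\in\mathcal H$ of $g$ such that, for each $i$, some normal coordinate system on $(\Sigma,h)$ contains copies of at least $c_*n$ of the triangles $D_r^{ik}$.*

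*Proof.* **Step 1: the mirrors.** Form the corners of each $D_r^{ik}$, using $\kappa=\kappa^{ik}$. The corner at $p_i$ is horizontal of length $R_0^i$, so it is the same for all $k$. The other corners have lengths $R_j^{ik}+O(r^2)$. We obtain $m(2n+1)$ covectors with distinct lengths. Let $\Lambda$ be the set of these lengths.

Fix $0\le\phi\in C_c^\infty(\mathbb R^2)$ with $\|\phi\|=1$. To each corner $(x,\xi)$ attach the wave packet given, in normal coordinates $y$ at $x$, by
$$u_{x,\xi}(y)=\sqrt2\,\delta^{-1}\phi(y/\delta)\cos(\lambda\xi\cdot y),\qquad\delta=c_0\sqrt{r/\lambda}.$$
The small absolute constant $c_0$ is chosen in Step 4. The defect measure of $u_{x,\xi}$ has mass $\frac12$ at each of $(x,\pm\xi)$, and the packet is microlocally $O(\lambda^{-\infty})$ elsewhere. Put
$$u=\sum u_{x,\xi},\qquad W=\varepsilon u,\qquad\varepsilon=\lambda^{-N}.$$
Then $\|W\|_{C^k}=O(\lambda^{k+1/2-N})$. Since $1.75^2<3.1$, we also have $\mathcal N_W(3.1)=O(\lambda^{-\infty})$.

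Fix an integer $N\ge\max(30,k_0+1)$ so large that $(1+W)g\in\mathcal B$ for large $\lambda$. Choose a rival $h_\lambda$ of this metric. Proposition 5, applied with a constant multiple of $\varepsilon$, gives
$$h_\lambda=(1+V)b_\lambda,\qquad b_\lambda\in\mathcal H,\qquad V=\varepsilon v,\qquad\|(1+P)v\|=O(1).$$
Pass to a sequence $\lambda\to\infty$ along which $b_\lambda\to h\in\mathcal H$ and $v$ has a defect measure $\mathsf m$ on $T^*\Sigma$. No mass escapes to infinite frequency. Since $\|V\|_\infty\to0$, the limit $h$ is a rival of $g$.

**Step 2: the rival has the same wavelengths.** Let $\mathsf n$ be the image of $\mathsf m$ under $|\xi|_h^2$, restricted to $(0,\infty)$. Apply (4.1) and (4.2) to both metrics and divide by $\varepsilon^2$. For every admissible $F$ we get
$$\int q_F\,d\mathsf n=\sum_{R\in\Lambda}q_F(R^2).$$
Thus $\mathsf n\otimes ds$ and $\sum_R\delta_{R^2}\otimes ds$ have the same image under $(X,s)\mapsto s(1-s)X$. Integrate $E^{iy}$, $y\in\mathbb R$, against these images, and note that
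$$\int_0^1(s(1-s))^{iy}\,ds=\frac{\Gamma(1+iy)^2}{\Gamma(2+2iy)}\ne0 .$$
Fourier uniqueness gives $\mathsf n=\sum_R\delta_{R^2}$. That is,
$$\operatorname{supp}\mathsf m\subset\big\{|\xi|\in\Lambda\cup\{0\}\big\},\qquad\mathsf m\{|\xi|=R\}=1\quad(R\in\Lambda).\tag{7.1}$$

**Step 3: the rival has almost no higher frequencies.** We first show that
$$\|V\|_\infty=o(\lambda\varepsilon).\tag{7.2}$$
Take a cutoff $0\le\psi\le1$ equal to $1$ near $\{0\}\cup\{R^2:R\in\Lambda\}$, with support of arbitrarily small measure $\eta$. By (4.4) for $\psi^2$ and Cauchy–Schwarz, $\limsup\lambda^{-1}\|\psi(P)v\|_\infty\le C\eta^{1/2}$. By (7.1), $(1-\psi(P))v\to0$ in $L^2$, so (2.1) shows that it is $o(\lambda)$ in $L^\infty$. This proves (7.2).

Let $3.1\le X<X'$. Choose an admissible $F$ that is nonincreasing on $[0,\infty)$, constant near $[0,X/4]$, and not constant on $[0,X'/4]$. Then $q_F\ge0$, and $q_F(Y)\ge c/(1+Y)$ for $Y\ge X'$. By (4.1) and (4.3),
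$$\Phi_F((1+W)g,\lambda^{-1})=O(\lambda^{1/2}\varepsilon^3).$$
The same bound holds for $h_\lambda$, by (2.2). Applying (4.1), (4.3) and (7.2) to $h_\lambda$ gives
$$\mathcal N_V(X')\le C\lambda^{-1}\mathcal N_V(X)+o(\lambda\varepsilon^3).$$
Start from $\mathcal N_V(3.1)=O(\varepsilon^2)$ and use this inequality $N$ times, along a subdivision of $[3.1,3.4]$. We obtain
$$\mathcal N_V(3.4)=o(\lambda\varepsilon^3).$$
So Lemma 7 applies to both $W$ and $V$.

**Step 4: one triangle.** Fix $i,k$. Put $\kappa=\kappa^{ik}$, and let $t_0$ be the perimeter of $D_r^{ik}$. For small $r$ we have $t_0\in[r,2r]$ and $3r<\tau$. Hence $\mathcal Z((1+W)g)=\mathcal Z(h_\lambda)$, and Lemma 7 gives
$$S^g_\lambda(u,u,u)=S_\lambda^{b_\lambda}(v,v,v)+o(1).$$

Using functions of $P$ and (7.1), split $v$, up to $o(1)$, into pieces whose defect measures lie on single sets $\{|\xi|=R\}$ with $R\in\Lambda\cup\{0\}$. Split $u$ into its wave packets.

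Consider a triangle in $g$ or in $h$ with perimeter $t_0$ and all angles at least $\pi/8$. Its corners are nonzero. Its angle sum is $\pi+O(r^2)$, so its corner lengths $R'$ satisfy $\kappa(R')=\kappa^{ik}+O(r^2)$, uniformly in $h\in\mathcal H$. If these lengths all belong to $\Lambda$ and $r$ is small, (G1) forces them to be the corner lengths of $D_r^{ik}$. The triangle then has the same angles as $D_r^{ik}$.

Let $u_0,u_1,u_2$ and $v_0,v_1,v_2$ be the pieces belonging to these three lengths, with index $0$ for $R_0^i$. Their norms all tend to $1$. Lemma 6(b) eliminates all other triples of pieces, so by symmetry
$$S^g_\lambda(u_0,u_1,u_2)=S_\lambda^{b_\lambda}(v_0,v_1,v_2)+o(1).\tag{7.3}$$

*Lower bound for the left side.* On the support of $u_0\otimes u_1\otimes u_2$ we have $\Xi=1$. By (6.1), the $\nu$-integral in $S_\lambda^g$ equals
$$2\pi\vartheta(\ell)(\kappa\lambda)^{9/2}\prod a_0+O(\lambda^4).$$
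Taylor's formula gives $\kappa(\ell-t_0)=-\sum\xi_j\cdot y_j+O(\delta^2/r)$, with an absolute constant. For small $c_0$, the cutoff $\beta$ equals $1$ on this support, and
$$\vartheta(\ell)=e^{i\kappa\lambda t_0}\,e^{-i\lambda\sum\xi_j\cdot y_j}\,e^{iO(c_0^2)} .$$

Expand the three cosines and rescale $y_j$ by $\delta$. Seven of the eight terms oscillate at frequency comparable to $\lambda\delta\to\infty$, and contribute $o(1)$. In the eighth, the linear phases cancel and the remaining phase is $O(c_0^2)$. Fix $c_0$ so that this phase is at most $1$ in absolute value. Since $|a_0|\asymp r^{-1/2}$,
$$\liminf|S_\lambda^g(u_0,u_1,u_2)|\ge c\,\lambda^{3/2}r^{-3/2}\delta^3=c\,c_0^3=:c_1 .$$
The constant $c_1>0$ is absolute.

*Upper bound for the right side.* Let $Z^{ik}\subset\{|\xi|=R_0^i\}$ be the compact set of zeroth corners of $h$-triangles with the same perimeter and ordered angles as $D_r^{ik}$. If $\psi\in C_c^\infty(T^*\Sigma)$ equals $1$ near $Z^{ik}$, Lemma 6(b) allows us to replace $v_0$ by $\operatorname{Op}(\psi)v_0$. Apply Lemma 6(a) and let $\psi$ decrease to $\mathbf 1_{Z^{ik}}$. With (7.3), this gives
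$$c_1\le C_*\,\mathsf m(Z^{ik})^{1/2}.$$

**Step 5: pigeonhole.** Put $c_*=\frac12(c_1/C_*)^2$. For fixed $i$, the $n$ sets $Z^{ik}$ lie in a set of $\mathsf m$-measure $1$, and each has measure at least $2c_*$. Some covector therefore belongs to at least $2c_*n$ of them.

The corresponding $h$-triangles share a vertex and a bisector. At least half of them have the same orientation at that vertex. These are copies in a single normal coordinate system. ∎

## 8. From triangles to an isometry

**Lemma 9.** *Fix $g$, $\mathcal H$ and the data of §7. Suppose a normal coordinate system for $h\in\mathcal H$ contains copies of $55$ of the triangles $D^{ik}_r$, with $i$ fixed. If $r$ is small, the Gauss curvatures in the two coordinate systems satisfy*
$$|\partial^\alpha K_g(0)-\partial^\alpha K_h(0)|\le Cr\qquad(|\alpha|\le9),$$
*with $C$ independent of $r$ and $h$.*

*Proof.* Rescale lengths by $1/r$. We get metrics $\tilde g,\tilde h$ in normal coordinates on a fixed ball, with curvatures $\tilde K(x)=r^2K(rx)$. Put $\eta=\|\tilde K_g-\tilde K_h\|_{C^2}$.

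In normal coordinates, a metric of curvature $K$ equals
$$|dx|^2+\frac{j(1,x)^2-1}{|x|^2}(x_1dx_2-x_2dx_1)^2,\qquad
j(t,x)=t-|x|^2\int_0^t(t-s)K(sx)\,j(s,x)\,ds .\tag{8.1}$$
This is the Jacobi equation in integral form. It shows that $\tilde g$ and $\tilde h$ are within $O(r^2)$ of the Euclidean metric in every $C^k$, and that $\|\tilde g-\tilde h\|_{C^2}\le C\eta$.

For the triangle $(0,\alpha z_1,\alpha'z_2)$, let $\Psi(\alpha,\alpha')$ be the pair formed by its angle at $\alpha z_1$ and its perimeter. In the Euclidean metric, $\Psi$ is injective with invertible differential. For a copy,
$$\Psi_{\tilde h}(\alpha,\alpha')=\Psi_{\tilde g}(1,1)=\Psi_{\tilde h}(1,1)+O(\eta).$$
Hence $(\alpha,\alpha')=(1,1)+O(\eta)$. The symmetric difference of a triangle and its copy thus has area $O(\eta)$.

The two triangles have equal angles, so by Gauss–Bonnet they have equal total curvature. Since $\tilde K_h=O(r^2)$, it follows that
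$$\Big|\int_{D^{ik}}(\tilde K_g-\tilde K_h)\,dx\Big|\le Cr^2\eta$$
for each of the $55$ indices.

Write $\tilde K_g-\tilde K_h=p+O_{C^2}(r^{12})$, where $p$ is the Taylor polynomial of degree $9$. By (G2), $\|p\|\le C(r^2\|p\|+r^{12})$, so $\|p\|\le Cr^{12}$. The coefficient of $x^\alpha$ in $p$ is $r^{2+|\alpha|}\partial^\alpha(K_g-K_h)(0)/\alpha!$, which gives the claim. ∎

Define
$$I_g=(K_g,\Delta_gK_g,\dots,\Delta_g^4K_g):M\to\mathbb R^5 .$$
By (8.1), the values of $I_g$ and $dI_g$ at the origin of normal coordinates are universal polynomials in the $9$-jet of $K_g$.

**Lemma 10.** *The metrics for which $I_g$ is an embedding are dense in every conformal class.*

*Proof.* For the metric $e^{2u}g$, the $j$-th component of $I$, $0\le j\le4$, is $e^{-2(j+1)u}\Delta_g^{j+1}u$ plus terms involving fewer derivatives of $u$. Its value can thus be prescribed using derivatives of $u$ of order $2j+2$. Its differential can be prescribed using those of order $2j+3$.

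By this triangular structure, the induced map $J^{11}(M,\mathbb R)\to J^1(M,\mathbb R^5)$ is a fibrewise submersion. Failure of immersion has codimension at least $4>\dim M$. Equality of values at two points has codimension $5>2\dim M$. By the jet and multijet transversality theorems [GG, Ch. II, §4], neither occurs for generic $u$. ∎

**Proof of Theorem 1.** It remains to show that $\mathcal B$ has empty interior. Suppose otherwise. By Lemma 10, it has an interior point $g$ for which $I_g$ is an embedding.

Take a dense sequence $p_1,p_2,\dots$ in $M$, and fix $n\ge55$ with $c_*n\ge55$. For each $m$, apply Proposition 8 and Lemma 9 to $p_1,\dots,p_m$, with $r$ so small that the errors in Lemma 9 are below $1/m$. This gives rivals $h_m$ of $g$, all in the same compact set $\mathcal H$. A subsequence converges to a rival $h$.

By compactness and density, for every $p\in M$ there are $p'\in\Sigma$ and a linear isometry $\iota:T_pM\to T_{p'}\Sigma$ such that
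$$I_h(p')=I_g(p),\qquad dI_h\circ\iota=dI_g .$$
Let $\Sigma_0$ be the closed set of all $p'$ that occur in such a relation.

Let $\varpi$ be a smooth retraction of a tubular neighbourhood onto $I_g(M)$. The map $\Upsilon=I_g^{-1}\circ\varpi\circ I_h$ is smooth near $\Sigma_0$. It maps $\Sigma_0$ onto $M$, and its differential at each point of $\Sigma_0$ is the isometry $\iota^{-1}$. By the area formula,
$$\operatorname{Area}(M)\le\operatorname{Area}(\Sigma_0)\le\operatorname{Area}(\Sigma)=\operatorname{Area}(M).$$
Since $\Sigma_0$ is closed, $\Sigma_0=\Sigma$. Thus $\Upsilon$ is a local isometry, hence a covering. Equality of areas makes it an isometry. This contradicts $d_{GH}(g,h)\ge\tau$. ∎

## 9. Proof of Proposition 2

We use a case of the classical fact that a word in two $2\times2$ matrices and its reverse have the same trace; see [BL, Proposition 3.4]. Word identities for transfer matrices are used for another inverse problem in [Y].

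Choose a small $0\le\alpha\in C_c^\infty(0,\frac16)$ that is positive exactly on an interval and is not symmetric about its midpoint. For $S=\{0,1,3\}$ and $S'=\{0,2,3\}$, put
$$f_S(x)=\sum_{j\in S}\alpha(x-j/6),\qquad g_S=(1+f_S(x_1))(dx_1^2+dx_2^2),$$
and similarly for $S'$. The spectrum of $g_S$ is the union, over $k\in\mathbb Z$, of the periodic spectra of
$$-u''+4\pi^2k^2u=E(1+f_S)u .$$
By Floquet theory, these eigenvalues, with multiplicity, are the zeros of the trace of the monodromy matrix minus $2$.

Let $A,B\in SL_2$ be the transfer matrices across a cell of length $\frac16$ with and without a bump. The two monodromies are $B^2ABA^2$ and $B^2A^2BA$. Since $A^2=(\operatorname{tr}A)A-1$, both have trace
$$(\operatorname{tr}A)\operatorname{tr}(B^2ABA)-\operatorname{tr}(B^3A).$$
So the two metrics are isospectral.

An isometry between them is conformal, hence an isometry of the flat torus. It would give $f_{S'}(x)=f_S(\pm x+c)$. The plus sign is impossible because $S'$ is not a translate of $S$ modulo $6$. The minus sign is impossible because $\alpha$ is asymmetric. ∎
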